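# Hopf's sign conjecture under logarithmic pinching

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hopf conjectured that a closed negatively curved manifold of dimension $n=2m$ satisfies $(-1)^m\chi>0$. This was known when the sectional curvatures lie within a factor $1-O(1/n)$ of one another. We prove it under pointwise pinching by $1-c/\log^2 n$. The main tool is a Wirtinger inequality for forms of arbitrary degree. It also determines, up to an exponential factor, the optimal constant in Gromov's stable systolic inequality for quaternionic projective spaces.

## 1. Introduction

### Previous results

Hopf's sign conjecture in negative curvature holds in dimensions 2 and 4 [Ch] and for Kähler manifolds [Gr2]. It is open in general in every even dimension $n\ge6$. A counterexample to its positive-curvature counterpart was recently announced [GFL].

The sign of the sectional curvature does not determine the sign of the Gauss–Bonnet integrand [Ge]. It is therefore natural to ask which pinching $-1\le\sec\le-\delta$ suffices. Two methods are known, and both require $1-\delta=O(1/n)$.

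* The integrand has the expected sign when the curvature operator is definite, which follows from pinching of this order; see Bourguignon and Karcher [BK]. This method can do no better. If $I$ is the tensor of constant curvature 1 and $R_{\rm FS}$ is the Fubini–Study tensor, then $I-\epsilon(R_{\rm FS}-I)$ is $(1-3\epsilon)$-pinched and has the eigenvalue $1-(n+1)\epsilon$.
* Donnelly and Xavier [DX] proved vanishing theorems for $L^2$ harmonic forms. With the refinements in [BB, JX], they give the conjecture for $-1\le\sec<-(1-2/n)^2$; see [Lü, Chapter 11]. To our knowledge, this is the best previous pinching result in high dimensions.

No pinching $\delta<1$ reduces the problem to hyperbolic manifolds [GT].

### New results

Let $\operatorname{Pf}(R)$ be the Gauss–Bonnet integrand, normalized by $\operatorname{Pf}(I)=1$. The Chern–Gauss–Bonnet theorem reads
$$\chi(M)=\frac{2}{\operatorname{vol}(S^n)}\int_M\operatorname{Pf}(R)\,dV.$$
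Logarithms are natural.

**Theorem A.** *Let $n=2m\ge4$ and*
$$\delta_n=1-\frac{10^{-8}}{\log^2n}.$$

1. *Every algebraic curvature tensor on $\mathbb R^n$ with $\delta_n\le\sec\le1$ satisfies $\operatorname{Pf}(R)\ge2^{-m}$.*
2. *Let $M^n$ be a closed Riemannian manifold, and let $\kappa(x)$ be the maximum of $|\sec|$ at $x$. If $-\kappa\le\sec\le-\delta_n\kappa$ at every point, then*
$$(-1)^m\chi(M)\ge\frac{2^{1-m}}{\operatorname{vol}(S^n)}\int_M\kappa^m\,dV.$$
*In particular, $(-1)^m\chi(M)>0$ unless $M$ is flat.*

The admissible width of the curvature interval thus grows from order $1/n$ to order $1/\log^2n$. We do not prove the full conjecture, and we do not obtain a pinching constant independent of $n$. The constant $10^{-8}$ is not optimized, so the improvement is asymptotic: $\delta_n<(1-2/n)^2$ for all $n\ge10^{12}$.

The *comass* $\|\alpha\|$ of a $d$-form is the maximum of $|\alpha(u_1,\dots,u_d)|$ over unit vectors.

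**Theorem B.** *Let $\alpha_1,\dots,\alpha_r$ be homogeneous complex alternating forms on a Hermitian space, of total degree $w\ge1$. Then*
$$\|\alpha_1\wedge\dots\wedge\alpha_r\|\le(8w)^{w/2}\prod_a\|\alpha_a\|.$$
*For real forms on a Euclidean space, the same holds with $(16w)^{w/2}$.*

The classical constant [Fe, §1.8] is the multinomial coefficient, which is $w^we^{O(w)}$ when the degrees are bounded. The order $w^{w/2}$ is optimal, because the standard symplectic form satisfies $\|\omega^k\|=k!$.

Recall that $\operatorname{stsys}_d$ is the least stable norm of an integral $d$-dimensional homology class of infinite order.

**Corollary C.** *Let $\sigma_k$ be the supremum of $\operatorname{stsys}_4^k/\operatorname{vol}$ over all metrics on $\mathbb{HP}^k$. Then*
$$\frac{(2k+1)!}{6^k}\le\sigma_k\le(64k)^{2k}.$$
*Hence $\sigma_k=k^{2k}e^{O(k)}$.*

Gromov's inequality [Gr1, Chapter 4] gives $\sigma_k\le k^{4k}e^{O(k)}$. Hebda and Katz [HK] replace the multinomial coefficient by $\prod_{j=2}^kC_{4j,4}^2$, where $C_{N,4}$ is the largest ratio of Euclidean norm to comass for 4-forms on $\mathbb R^N$. Random forms give $C_{N,4}^2\ge cN^3$, so that bound is at least $k^{3k}e^{-O(k)}$. The lower bound in Corollary C is Berger's value for the symmetric metric, which is not optimal for $k=2$ [BKSW].

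### Method and credit

Our proof of Theorem B resembles the argument of Li, Matinpour and Petersen [LMP]. They average nonnegative operators over frames, then add the Hodge dual inequality from the complementary degree so that the uncontrolled term cancels.

We apply two analogous steps to exterior multiplication and iterate them. Adding the Hodge dual lowers the degree of an odd form (Lemma 2.2). Invariant integration over frames lowers the degree of an even form. Alternating the two gives Theorem B, from which we deduce that certain Berezin integrals never vanish.

The cancellation in Lemma 2.2 is also familiar, as an anticommutator estimate, in the theory of fermions; see [Chr, HO]. Our change of variables in Section 3 is modeled on the approximate transport maps of [BFG]. Theorem 3.1 is in the spirit of Barvinok's zero-free regions [Ba].

## 2. A Hölder inequality for wedge products

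Let $\Lambda^d$ be the space of complex alternating $d$-forms on $\mathbb C^N$. The products $e_S$ of coordinate functions, with $|S|=d$, are an orthonormal basis. Write $|\cdot|$ for the resulting norm and $\varepsilon_\alpha$ for left multiplication by $\alpha$. Put $\partial_S=\varepsilon_{e_S}^*$. In particular, $\partial_i$ is contraction with the $i$th basis vector.

A *vector-valued form* is a finite family $\alpha=(\alpha_\mu)$ of forms of the same degree. Set
$$|\alpha|^2=\sum_\mu|\alpha_\mu|^2,\qquad \alpha\wedge\beta=(\alpha_\mu\wedge\beta_\nu)_{\mu,\nu},\qquad D^j\alpha=(\partial_S\alpha_\mu)_{|S|=j,\ \mu},$$
and $D=D^1$. Reordering the factors of a product does not change its norm.

Fix $r\ge1$. For $\alpha$ of degree $d$, define
$$[\alpha]=\big(\mathbb E\,|\alpha(z_1,\dots,z_d)|^{2r}\big)^{1/2r},$$
where the $z_i$ are independent standard complex Gaussian vectors in $\mathbb C^N$. If $d=0$, then $[\alpha]=|\alpha|$.

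**Proposition 2.1.** *Any $r$ vector-valued forms of total degree $w$ satisfy*
$$|\alpha_1\wedge\dots\wedge\alpha_r|\le2^w\prod_a[\alpha_a].$$

We first prove the cancellation lemma. Let $*$ be the conjugate-linear Hodge star.

**Lemma 2.2 (complementary degrees).** *If $\tau\in\Lambda^d$ with $d$ odd, and $v\in\Lambda^p$, then*
$$|\tau\wedge v|^2+|\tau\wedge *v|^2=\sum_{j=1}^d(-1)^{j-1}|D^j\tau\wedge v|^2.$$
*Consequently, for vector-valued $\tau$ of odd degree and any vector-valued $v$,*
$$|\tau\wedge v|^2\le\sum_{j\text{ odd}}|D^j\tau\wedge v|^2.\tag{2.1}$$

*Proof.* We claim that for $\sigma,\tau\in\Lambda^d$,
$$\varepsilon_\sigma\varepsilon_\tau^*=\sum_S(-1)^{d-|S|}\,\varepsilon_{\partial_S\tau}^*\,\varepsilon_{\partial_S\sigma}.\tag{2.2}$$
Both sides are sesquilinear. We may therefore take $\sigma=e_U\wedge e_P$ and $\tau=e_U\wedge e_Q$, where $U,P,Q$ are disjoint and $|P|=|Q|=t$. Put $\pi_i=\varepsilon_{e_i}\partial_i$, so that $1-\pi_i=\partial_i\varepsilon_{e_i}$.

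The left side of (2.2) is $\big(\prod_{i\in U}\pi_i\big)\varepsilon_{e_P}\varepsilon_{e_Q}^*$. On the right, only sets $S\subset U$ contribute. Writing $S'=U\setminus S$, their sum is
$$\Big(\sum_{S'\subset U}(-1)^{|S'|}\prod_{i\in S'}(1-\pi_i)\Big)(-1)^t\varepsilon_{e_Q}^*\varepsilon_{e_P}
=\Big(\prod_{i\in U}\pi_i\Big)\varepsilon_{e_P}\varepsilon_{e_Q}^*.$$
This proves (2.2).

Now take $\sigma=\tau$, evaluate the quadratic forms on $v$, and use $|\varepsilon_\tau^*v|=|\tau\wedge*v|$. This gives the identity. Discarding terms and summing over components gives (2.1). ∎

We need three further facts.

**(a)** Integrating $|\alpha(z_1,\dots,z_d)|^2$ over $z_1,\dots,z_j$ gives $j!\,|D^j\alpha(z_{j+1},\dots,z_d)|^2$. By Jensen's inequality,
$$[D^j\alpha]^2\le[\alpha]^2/j!.\tag{2.3}$$

**(b)** For $u\in\Lambda^q$ we have $\sum_i|\partial_iu|^2=q|u|^2$. Taking adjoints gives $|\sum_ie_i\wedge u_i|^2\le q\sum_i|u_i|^2$ for $u_i\in\Lambda^{q-1}$. A scalar form $\gamma$ of degree $d\ge1$ equals $\frac1d\sum_ie_i\wedge\partial_i\gamma$. Hence
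$$|\gamma\wedge v|^2\le\frac{d+\deg v}{d^2}\,|D\gamma\wedge v|^2.\tag{2.4}$$

**(c)** For $\beta=(\beta_\mu)$ of degree $d\ge1$, put $\beta_g=\sum_\mu g_\mu\beta_\mu$, where $g$ is a standard complex Gaussian vector. Then
$$\mathbb E_g[D\beta_g]^{2r}=[\beta]^{2r}.\tag{2.5}$$
Indeed, every linear functional $\phi$ satisfies $\mathbb E|\phi(z)|^{2r}=r!\,|\phi|^{2r}$. Integrating $|\beta_g(z_1,\dots,z_d)|^{2r}$ first in $g$ gives $r!\,[\beta]^{2r}$. Integrating first in $z_1$ gives $r!\,\mathbb E_g[D\beta_g]^{2r}$.

*Proof of Proposition 2.1.* Fix $W$ and set
$$C_d=\exp\Big(\frac{eW}{2}\sum_{2\le j\le d,\ j\text{ even}}j^{-2}\Big)\le\exp\Big(\frac{e\pi^2W}{48}\Big)\le2^W.$$
We prove by induction on $d$ that
$$|\alpha_1\wedge\dots\wedge\alpha_r|^2\le C_d\,2^w\prod_a[\alpha_a]^2\tag{2.6}$$
whenever all degrees are at most $d$ and the total degree $w$ is at most $W$. Taking $W=w$ then proves the proposition. The case $d=0$ is an equality.

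*Odd $d$.* Apply (2.1) in turn to each factor of degree $d$. Then apply the induction hypothesis and (2.3) to every resulting term. Each factor so treated multiplies the bound $C_{d-1}2^w\prod_a[\alpha_a]^2$ by at most
$$\sum_{j\text{ odd}}\frac{2^{-j}}{j!}=\sinh\tfrac12<1.$$
This proves (2.6).

*Even $d$.* We may assume that all $[\alpha_a]=1$, and that the factors of degree $d$ are $\alpha_1,\dots,\alpha_s$ with $s\ge1$. Let $v$ be the product of the other factors. Let $\beta$ be the concatenation of the families $\alpha_1,\dots,\alpha_s$, divided by $\sqrt s$. Minkowski's inequality in $L^r$ gives $[\beta]\le1$.

The family $\beta^{\wedge s}\wedge v$ contains $s!$ copies of $s^{-s/2}\alpha_1\wedge\dots\wedge\alpha_s\wedge v$. Since $s^s/s!\le e^s$,
$$|\alpha_1\wedge\dots\wedge\alpha_r|^2\le e^s|\beta^{\wedge s}\wedge v|^2.$$
Even forms commute, so $\beta_{\mu_1}\wedge\dots\wedge\beta_{\mu_s}\wedge v$ is symmetric in $\mu_1,\dots,\mu_s$. The Gaussian moment formula therefore gives
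$$\mathbb E_g|\beta_g^{\wedge s}\wedge v|^2=s!\,|\beta^{\wedge s}\wedge v|^2.$$
Apply (2.4) $s$ times, and then the induction hypothesis:
$$|\alpha_1\wedge\dots\wedge\alpha_r|^2\le\frac1{s!}\Big(\frac{eW}{d^2}\Big)^s\,\mathbb E_g|(D\beta_g)^{\wedge s}\wedge v|^2
\le\frac1{s!}\Big(\frac{eW}{2d^2}\Big)^sC_{d-1}2^w\,\mathbb E_g[D\beta_g]^{2s}.$$
Since $s\le r$, the last expectation is at most 1 by (2.5). The right side is thus at most $e^{eW/(2d^2)}C_{d-1}2^w=C_d2^w$. ∎

*Proof of Theorem B.* Discard factors of degree zero, so that $r\le w$. To evaluate the product on $w$ linearly independent unit vectors, restrict all forms to their span. We may thus assume $N=w$, and then the comass of the product equals its norm.

In $\mathbb C^w$ we have
$$\mathbb E|z|^{2r}=w(w+1)\cdots(w+r-1)\le(2w)^r.$$
Hence $[\alpha_a]\le(2w)^{\deg\alpha_a/2}\|\alpha_a\|$, and Proposition 2.1 gives the complex case.

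Complexification multiplies the norm of a real $d$-linear form by at most $2^{d/2}$, because $|\operatorname{Re}u|+|\operatorname{Im}u|\le\sqrt2\,|u|$. This gives the real case. ∎

*Proof of Corollary C.* We follow Gromov's argument. If a closed form $\eta$ represents a generator of $H^4(\mathbb{HP}^k;\mathbb Z)$, then
$$1=\Big|\int\eta^k\Big|\le(64k)^{2k}\big(\sup\|\eta\|\big)^k\operatorname{vol}.$$
The comass norm on cohomology is dual to the stable norm on homology [Gr1, Chapter 4]. Hence the infimum of $\sup\|\eta\|$ over all representatives is $1/\operatorname{stsys}_4$, which proves the upper bound. The symmetric metric gives the lower bound [BKSW, §4]. ∎

## 3. A zero-free theorem

Let $n\ge4$, and let $\mathcal G$ be the algebra of alternating forms on $\mathbb C^{2n}$, with coordinate functions $x_1,\dots,x_n,y_1,\dots,y_n$. We now omit the symbol $\wedge$. Let $\int h$ be the coefficient of $x_1y_1\cdots x_ny_n$ in $h$, and put
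$$\omega=\sum_ix_iy_i,\qquad\langle h\rangle=\int e^\omega h.$$
Since $e^\omega=\prod_i(1+x_iy_i)$, the number $\langle h\rangle$ is the sum, over $S\subset\{1,\dots,n\}$, of the coefficients of $\prod_{i\in S}x_iy_i$ in $h$.

For a 4-linear form $T$ on $\mathbb C^n$, let $\|T\|$ be its maximum modulus on unit vectors. Write $T(x,x,y,y)=\sum T_{ijkl}x_ix_jy_ky_l$.

**Theorem 3.1.** *If $\|T\|\le10^{-7}/(n\log^2n)$, then $\langle e^{T(x,x,y,y)}\rangle\ne0$.*

We will change variables so as to remove the exponent up to order $\log n$, and control the remainder by Theorem B. Set
$$L=\lceil\log n\rceil\ge2,\qquad\ell=4L+4,\qquad\rho=7\ell\sqrt n.$$
Then
$$\rho^2=784(L+1)^2n,\qquad Ln/\rho^2\le1/3000,\qquad(L+1)^2\le6\log^2n.\tag{3.1}$$
In particular, $10^{-7}/(n\log^2n)\le10^{-3}\rho^{-2}$. It therefore suffices to prove that
$$\langle e^{\lambda T(x,x,y,y)}\rangle\neq0\quad\text{when }\|T\|\le\rho^{-2}\text{ and }|\lambda|\le10^{-3}.\tag{3.2}$$

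### Two norms

We use forms with values in $\mathbb C$, in $\mathbb C^n$ with its Hermitian norm, or in $n\times n$ matrices with the operator norm. Comass is defined using these norms. If $h^{(d)}$ is the degree $d$ part of $h$, put
$$\|h\|_\rho=\sum_d\frac{\rho^d}{d!}\,\|h^{(d)}\|.$$
The shuffle formula for the product of a $p$-form and a $q$-form has $\binom{p+q}p$ terms. Hence $\|\cdot\|_\rho$ is submultiplicative for scalar and matrix products. Likewise, for $\mathbb C^n$-valued forms $u_i$,
$$\|T(u_1,u_2,u_3,u_4)\|_\rho\le\|T\|\prod_i\|u_i\|_\rho.$$
Also $\|x\|_\rho=\|y\|_\rho=\rho$, and each entry of a matrix $J$ has norm at most $\|J\|_\rho$.

For $h\in\mathcal G$, define
$$\mathcal N(h)=\inf\Big\{\sum_i\prod_a\|h_{i,a}\|_\rho\ :\ h=\sum_i\prod_ah_{i,a},\ \ \deg h_{i,a}\le\ell\Big\},$$
where all sums and products are finite. This is a submultiplicative norm on the finite-dimensional algebra $\mathcal G$. It dominates $\|\cdot\|_\rho$ and agrees with it in degrees at most $\ell$.

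**Lemma 3.2.** *For every $h\in\mathcal G$, $|\langle h\rangle|\le\mathcal N(h)$.*

*Proof.* It suffices to show $|\langle h_1\cdots h_r\rangle|\le\prod_a\|h_a\|_\rho$ for homogeneous $h_a$ of degrees $d_a\le\ell$. This is trivial unless $\sum_a d_a=2k$ with $1\le k\le n$.

In that case $\langle h_1\cdots h_r\rangle$ is a sum of $\binom nk$ coefficients, each bounded by the comass. Theorem B gives
$$|\langle h_1\cdots h_r\rangle|\le\Big(\frac{en}k\Big)^k(16k)^k\prod_a\|h_a\|\le\prod_a(7\sqrt n)^{d_a}\|h_a\|.$$
For $d\le\ell$ we have $d!\le\ell^d$, so $(7\sqrt n)^d\le\rho^d/d!$. ∎

### Change of variables

From now on $\partial_j=\partial/\partial y_j$, and all derivatives are left derivatives, that is, contractions. The next lemma is Berezin's formula [Be]. We include a proof to fix the signs.

**Lemma 3.3.** *Let $f_1,\dots,f_n\in\mathcal G$ be odd, put $J_{ij}=\partial_jf_i$, and assume $\|J\|_\rho<1$. Then for every $\phi\in\mathcal G$,*
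$$\int\phi(x,y)=\int e^{-\operatorname{tr}\log(1+J)}\,\phi(x,y+f).$$

*Proof.* For $0\le t\le1$ put
$$G=1+tJ,\qquad\mu=e^{-\operatorname{tr}\log G},\qquad v=G^{-1}f,\qquad\phi_t=\phi(x,y+tf).$$
The entries of $G$ are even, hence central. The chain rule gives
$$\dot\phi_t=\sum_jv_j\partial_j\phi_t,\qquad\dot\mu=-\mu\operatorname{tr}(G^{-1}J),\qquad\partial_j\mu=-\mu\operatorname{tr}(G^{-1}\partial_jG).$$
Differentiate $f=Gv$. The elements $\partial_kG_{ij}=-\partial_jG_{ik}$ are odd, so
$$J_{ik}=\sum_j\big(v_j\partial_jG_{ik}+G_{ij}\partial_kv_j\big).$$
Multiplying by $G^{-1}$ and taking the trace gives $\dot\mu=-\sum_j\partial_j(v_j\mu)$. Therefore
$$\frac d{dt}(\mu\phi_t)=-\sum_j\partial_j(v_j\mu\phi_t).$$
The right side has no top-degree component, so $\int\mu\phi_t$ is constant. ∎

### Proof of (3.2)

**Step 1: two linear operators.** Let $\mathcal G_j$ be the span of the monomials with $j$ factors $x$ and $j$ factors $y$. Put $\mathcal G_*=\bigoplus_j\mathcal G_j$. Define linear operators on $\mathcal G_*$, vanishing on constants, by
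$$(Ah)_i=\frac1j\frac{\partial h}{\partial x_i},\qquad(Bh)_{ik}=\partial_k(Ah)_i\qquad(h\in\mathcal G_j,\ j\ge1).$$
Euler's identity gives
$$\sum_ix_i(Ah)_i=h-h^{(0)}.\tag{3.3}$$
Contraction with a unit vector does not increase comass. Hence, for $h\in\mathcal G_j$, both $Ah$ and $Bh$ have comass at most $\|h\|/j$. It follows that if $h\in\mathcal G_*$ has degree at most $2k+2$, with $k\ge1$, then
$$\|Ah\|_\rho\le\frac2\rho\|h\|_\rho,\qquad\|Bh\|_\rho\le\frac{2(2k+1)}{\rho^2}\|h\|_\rho\le\frac{6k}{\rho^2}\|h\|_\rho.\tag{3.4}$$
For $k\le L$, the operator $\operatorname{tr}B$ preserves the space of such $h$. By (3.1) its norm there is at most $1/2$. Thus $1-\operatorname{tr}B$ has an inverse of norm at most 2 on that space.

**Step 2: the substitution.** We seek $h=\sum_{k=1}^L\lambda^kh_k$, where $h_k\in\mathcal G_*$ has degree at most $2k+2$. Put $f=Ah$, $J=Bh$, $J_k=Bh_k$, and
$$\Psi=h+\lambda T(x,x,y+f,y+f)-\operatorname{tr}\log(1+J).\tag{3.5}$$
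As a formal series in $\lambda$, we have $\Psi=(1-\operatorname{tr}B)h+q$, where
$$q=\sum_{k\ge1}\lambda^kq_k=\lambda T(x,x,y+f,y+f)+\sum_{s\ge2}\frac{(-1)^s}s\operatorname{tr}J^s.$$
The coefficient $q_k$ lies in $\mathcal G_*$ and depends only on $h_1,\dots,h_{k-1}$. It has degree at most $2k+2$, because $\deg Ah_i\le2i+1$ and $\deg J_i\le2i$. We may therefore define recursively
$$h_k=-(1-\operatorname{tr}B)^{-1}q_k\qquad(1\le k\le L).$$
Then $\Psi$ has no terms of order at most $L$ in $\lambda$.

**Step 3: the size of the substitution.** Put $b_k=6k\|h_k\|_\rho/\rho^2$. By Step 1,
$$\|J_k\|_\rho\le b_k,\qquad\|Ah_k\|_\rho\le\frac{\rho\, b_k}{3k},\qquad b_k\le\frac{12k}{\rho^2}\|q_k\|_\rho.$$
Let $t=1/50$. We claim that
$$\sum_{k=1}^Kb_kt^k\le\tfrac12\qquad(0\le K\le L).\tag{3.6}$$
This is trivial for $K=0$. Assume it for $K-1$, and set
$$b(\lambda)=\sum_{1\le k<K}b_k\lambda^k,\qquad a(\lambda)=1+\sum_{1\le k<K}\frac{b_k}{3k}\lambda^k.$$
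Then $b(t)\le1/2$, $a(t)\le7/6$ and $ta'(t)\le1/6$. For $k\le K$, the norm $\|q_k\|_\rho$ is at most the coefficient of $\lambda^k$ in
$$\rho^2\lambda\, a(\lambda)^2+n\sum_{s\ge2}\frac{b(\lambda)^s}s.$$
Consequently,
$$\sum_{k=1}^Kb_kt^k\le12t\big(a(t)^2+2a(t)\,ta'(t)\big)+\frac{12Ln}{\rho^2}\cdot\frac14\le21t+10^{-3}<\frac12.$$
This proves (3.6).

For $|\lambda|\le t$, all the series above therefore converge absolutely, and $\|J\|_\rho\le1/2$. Apply Lemma 3.3 to $\phi=e^{\omega+\lambda T(x,x,y,y)}$. Using (3.3), we obtain
$$\langle e^{\lambda T(x,x,y,y)}\rangle=e^{-h^{(0)}}\langle e^\Psi\rangle.\tag{3.7}$$

**Step 4: the remainder.** Let $|\lambda|\le10^{-3}=t/20$. By Step 2, $\Psi$ is the sum of the terms of order greater than $L$ in (3.5). The polynomial $h$ has no such terms.

The term containing $T$ has exterior degree at most $4L+4=\ell$. Since $n\le e^L$ and $L\ge2$, its contribution to $\mathcal N(\Psi)$ is at most
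$$20^{-L-1}\rho^2t\,(7/6)^2\le1.1\,(L+1)^2(e/20)^L<\tfrac15.$$

Next consider $\operatorname{tr}(J_{k_1}\cdots J_{k_s})$, where $k=k_1+\dots+k_s>L$. Split the product into consecutive blocks, closing a block as soon as its indices sum to at least $L$. This writes the product as $P_1\cdots P_p$ with $p\le1+k/L$.

The indices in each block sum to less than $2L$, so each $P_i$ has exterior degree at most $\ell$. The trace is a sum of $n^p$ products of entries of the $P_i$. Since $n^{1/L}\le e$,
$$\mathcal N\big(\operatorname{tr}(J_{k_1}\cdots J_{k_s})\big)\le n^p\,b_{k_1}\cdots b_{k_s}\le ne^k\,b_{k_1}\cdots b_{k_s}.$$
For $k>L$ we have $e^k|\lambda|^k\le(e/20)^{L+1}t^k$. By (3.6), the logarithm in (3.5) therefore contributes at most
$$n(e/20)^{L+1}\sum_{s\ge1}\frac{2^{-s}}s\le(e^2/20)^L<\tfrac15.$$

Thus $\mathcal N(\Psi)<1/2$. Lemma 3.2 now gives
$$|\langle e^\Psi\rangle-1|\le e^{1/2}-1<1.$$
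By (3.7), this proves (3.2) and hence Theorem 3.1. ∎

## 4. Proof of Theorem A

Our convention is that $R(X,Y,X,Y)$ is the sectional curvature for orthonormal $X,Y$. Put
$$\widehat R=\tfrac12\sum_{i,j,k,l}R_{ijkl}\,x_iy_kx_jy_l.$$
For $I_{ijkl}=\delta_{ik}\delta_{jl}-\delta_{il}\delta_{jk}$ this gives $\widehat I=\omega^2$. The number $\int\widehat R^{\,m}$ is a fixed multiple of the usual double alternating sum defining the Gauss–Bonnet integrand. Since $\int\omega^n=n!$,
$$\operatorname{Pf}(R)=\frac1{n!}\int\widehat R^{\,m}.\tag{4.1}$$

Suppose that $\delta_n\le\sec(R)\le1$. Write $R=\frac{1+\delta_n}2(I+E)$. Then
$$|\sec(E)|\le\epsilon:=\frac{1-\delta_n}{1+\delta_n}\le\frac{0.51\cdot10^{-8}}{\log^2n}.$$

**The norm of $E$.** We use Berger's polarization argument. The form
$$S(X,Z;Y,W)=\tfrac12\big(E(X,Y,Z,W)+E(X,W,Z,Y)\big)$$
is symmetric in $X,Z$ and in $Y,W$, and satisfies $|S(X,X;Y,Y)|\le\epsilon|X|^2|Y|^2$. A real symmetric bilinear form attains its norm on the diagonal. Applying this twice gives $|S|\le\epsilon$ on real unit vectors.

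The Bianchi identity gives
$$\tfrac32E(X,Y,Z,W)=S(X,Z;Y,W)-S(X,W;Y,Z).$$
Thus $|E|\le4\epsilon/3$ on real unit vectors, and $\|E\|\le16\epsilon/3$ after complexification. It follows that $\widehat E/2=T(x,x,y,y)$, where $T=-E/4$ has norm at most $4\epsilon/3$.

**A polynomial with small roots.** Define
$$P(s)=\int e^{s\omega+\widehat E/2}.$$
This is a real, monic, even polynomial of degree $n$. For $s\ne0$, rescaling $x$ gives
$$P(s)=s^n\big\langle e^{s^{-2}T(x,x,y,y)}\big\rangle.$$
Put $\nu=n/14$. If $|s|^2\ge\nu$, then
$$\|s^{-2}T\|\le\frac{56\,\epsilon}{3n}\le\frac{10^{-7}}{n\log^2n},$$
so $P(s)\ne0$ by Theorem 3.1. Hence
$$P(s)=\prod_{i=1}^m(s^2-\zeta_i)\qquad\text{with all }|\zeta_i|<\nu.$$
For real $s$ with $s^2\ge\nu$, the value $P(s)$ is positive and is at least $(s^2-\nu)^m$. For $s^2<\nu$ we have $|P(s)|\le(2\nu)^m$. Thus, for all real $s$,
$$P(s)\ge(s^2-\nu)_+^m-(2\nu)^m.\tag{4.2}$$

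**Averaging.** Let $\xi$ be a standard real Gaussian variable. Then $\mathbb E\,e^{\xi\omega}=e^{\omega^2/2}=e^{\widehat I/2}$. By (4.1),
$$\mathbb E\,P(\xi)=\int e^{(\widehat I+\widehat E)/2}=(n-1)!!\,\operatorname{Pf}(I+E).$$
Put $\mu=(\mathbb E\,\xi^{2m})^{1/m}=((n-1)!!)^{1/m}$. Concavity of the logarithm gives
$$\log(2j-1)\ge\tfrac12\int_{2j-2}^{2j}\log u\,du.$$
Summing over $1\le j\le m$ gives $\mu\ge n/e$, so $\nu\le\mu/5$.

By Minkowski's inequality, $\mathbb E(\xi^2-\nu)_+^m\ge(\mu-\nu)^m$. Taking expectations in (4.2) and dividing by $\mu^m$ yields
$$\operatorname{Pf}(I+E)\ge(4/5)^m-(2/5)^m\ge\tfrac34(4/5)^m.$$
Since $(1+\delta_n)/2\ge0.99$ and $m\ge2$, we conclude that $\operatorname{Pf}(R)\ge2^{-m}$. This proves part 1.

For part 2, apply part 1 to $-R/\kappa$ at each point where $\kappa>0$. This gives
$$(-1)^m\operatorname{Pf}(R)\ge2^{-m}\kappa^m.$$
Both sides vanish where $\kappa=0$. Integrating and applying the Chern–Gauss–Bonnet theorem completes the proof. ∎
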